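\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathbf h}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\e}{\varepsilon}
\newcommand{\sG}{\mathscr G}
\newcommand{\sS}{\mathscr S}
\newcommand{\sA}{\mathscr A}
\newcommand{\sL}{\mathscr L}
\newcommand{\sN}{\mathscr N}
\newcommand{\sT}{\mathscr T}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fJ}{\mathfrak J}
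\newcommand{\fD}{\mathfrak D}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fT}{\mathfrak T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}

\title{Kardar-Parisi-Zhang Equation from Exclusion Processes with Finite-Variance Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the KPZ equation from weakly asymmetric exclusion processes on $\Z$ whose jumps have finite variance. The asymmetry is unconstrained, and the initial height may be any continuous profile of subquadratic growth. Finite variance is necessary. Under the same hypothesis step initial data gives the narrow-wedge solution, with an explicit normalization that can differ from the classical one. Convergence holds for all measure-valued Cole-Hopf initial data if and only if jumps longer than $L$ carry variance $o(1/\log L)$. These results remove the finite-range assumption and the constraint on the asymmetry from \cite{Y}, and they take \cite{GJ} out of equilibrium at its optimal moment condition. The proof combines a local entropy production bound in infinite volume with an approximate comparison principle for the height function.
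\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The weak universality conjecture predicts that one-dimensional interfaces with a weak drive are described at large scales by the equation of Kardar, Parisi and Zhang \cite{KPZ},
\begin{equation}\label{KPZ}
\partial_t\h=\tfrac{\alpha}{2}\partial_X^2\h-\tfrac{\alpha'}{2}|\partial_X\h|^2+\alpha^{1/2}\xi .
\end{equation}
Here $\xi$ is space-time white noise. With $\lambda=\alpha'/\alpha$, the solution is by definition $\h=-\lambda^{-1}\log\bZ$, where $\bZ$ solves the stochastic heat equation (SHE)
\begin{equation}\label{SHE}
\partial_t\bZ=\tfrac{\alpha}{2}\partial_X^2\bZ-\lambda\alpha^{1/2}\bZ\xi .
\end{equation}
This has a unique mild solution for every initial measure that integrates $e^{-qX^2}$ for all $q>0$; see \cite{CD}.

Bertini and Giacomin \cite{BG} obtained \eqref{KPZ} from the nearest-neighbor exclusion process, whose exponentiated height solves a discrete SHE exactly. Longer jumps destroy this identity. Dembo and Tsai \cite{DT} treated jumps of length at most $3$, and Yang \cite{Y} treated any finite range. Both results require the asymmetric rates to be, to leading order, one particular linear function of the symmetric rates. Removing that constraint is posed as a problem in \cite{Y}. In equilibrium, on the other hand, Gon\c calves and Jara \cite{GJ} need only finite variance. We show that finite variance also suffices far from equilibrium, and we determine the effect of heavy tails on singular initial data.

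\subsection{The Model}
We use the process of \cite{Y} with unbounded range.
\begin{itemize}
\item A configuration is $\eta\in\{\pm1\}^\Z$, where $+1$ is a particle. Fix $\alpha_k\ge0$ and $\gamma_k\in\R$ for $k\geq1$, with $\alpha_1>0$ and $\sum\alpha_k=1$. The spins at $y$ and $y+k$ are exchanged at rate
$\frac12N^2\alpha_k\big(1+\frac12N^{-1/2}\gamma_k(\eta_{y+k}-\eta_y)\big)$.
\item Set $\alpha=\sum k^2\alpha_k$, $\alpha'=\sum k\alpha_k\gamma_k$, $\lambda=\alpha'/\alpha$ and $\fT(L)=\sum_{k>L}k^2\alpha_k$.
\end{itemize}

\begin{definition}
The renormalized height $\h^N_t$ satisfies $\h^N_t(\frac xN)-\h^N_t(\frac{x-1}N)=N^{-1/2}\eta_{t,x}$ and is linearly interpolated. The value $\h_0^N(0)$ is arbitrary. An exchange at $y<z$ adds $N^{-1/2}(\eta_z-\eta_y)$ to the height at the sites $y\le x<z$. Between exchanges the whole profile has velocity $-\mathfrak v_N$, where
\[
\mathfrak v_N=\tfrac12\alpha'N-\tfrac1{24}\alpha'\lambda^2 .
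\]
The microscopic Cole-Hopf transform is $\bZ^N=\exp(-\lambda\h^N)$.
\end{definition}

\begin{ass}\label{ass}
We have $\alpha<\infty$, $\sup_k|\gamma_k|<\infty$ and $\alpha'\neq0$.
\end{ass}
For fixed $\gamma_k$, boundedness is needed for the rates to be nonnegative. The $\gamma_k$ may also depend on $N$, provided that the bound is uniform and $\alpha'$ is fixed.

\subsection{Main Theorems}
Convergence on $I\times\R$ means convergence in law in $\mathbf D(I',\mathbf C(\mathbb K))$ for all compact intervals $I'\subseteq I$ and $\mathbb K\subseteq\R$. Initial data are independent of the dynamics.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, suppose that $\h^N_0$ converges in law, locally uniformly, to a continuous function $\h_0$, and that $\sup_X(|\h^N_0(X)|-qX^2)$ is tight in $N$ for every $q>0$. Then $\h^N$ converges on $[0,\infty)\times\R$ to the solution of \eqref{KPZ} with initial data $\h_0$.

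Conversely, suppose $\alpha=\infty$ and the initial spins are independent and uniform. Then $\h^N_t-\h^N_t(0)$, which is a function of the spins alone, is not tight in $\mathbf D([0,1],\mathbf C([-1,1]))$.
\end{theorem}

If the limiting Cole-Hopf data may vanish or be singular, the threshold moves by a logarithm.

\begin{theorem}\label{thm:general}
Under Assumption \ref{ass}, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\fT(L)\log L\to0$ as $L\to\infty$.
\item Whenever $\bZ_0^N(X)dX$ converges vaguely in law to a measure $\bZ_0$, and $\int e^{-qX^2}\bZ^N_0\,dX$ is tight for every $q>0$, the process $\bZ^N$ converges on $(0,\infty)\times\R$ to the solution of \eqref{SHE} with initial data $\bZ_0$.
\end{enumerate}
If (i) holds and the data in (ii) converge locally uniformly, then the convergence holds on $[0,\infty)\times\R$.
\end{theorem}

\begin{itemize}
\item Finite range implies (i), and the near-stationary data of \cite{Y} are admissible in (ii). So Theorem \ref{thm:general} contains the main theorem of \cite{Y}, with an explicit counter-term and no constraint on $\gamma_k$.
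\item As in \cite{Y}, we assume $\alpha_1>0$ and scale around particle density $\frac12$. We do not treat other densities.
\end{itemize}

\subsection{Narrow-Wedge Initial Measure}
For step data, finite variance is enough once the normalization is corrected. Define
\[
\mathfrak a_N=\frac1{2\alpha}\sum_{k>N^{1/2}}k^2\alpha_k\log\min(kN^{-1/2},N).
\]
\begin{theorem}\label{thm:wedge}
Under Assumption \ref{ass}, start from the step configuration with $\bZ_0^N(X)=\frac12|\lambda|N^{1/2}e^{-|\lambda|N^{1/2}|X|}$. Then $e^{-\mathfrak a_N}\bZ^N$ converges on $(0,\infty)\times\R$ to the solution of \eqref{SHE} with initial data $\delta_0$.
\end{theorem}
Here $\bZ^N_0\to\delta_0$, as in \cite{ACQ}. Nevertheless $\mathfrak a_N$ need not vanish, because
\begin{equation}\label{aN}
\tfrac1{4\alpha}\fT(N)\log N\le\mathfrak a_N\le\tfrac1{2\alpha}\fT(N^{1/2})\log N .
\end{equation}
For example, $\alpha_k\asymp k^{-3}(\log k)^{-3/2}$ gives $\mathfrak a_N\asymp(\log N)^{1/2}$.

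\subsection{Background}
Energy solutions \cite{GJ,GJS,GP} apply to many models, but require initial data of bounded entropy relative to equilibrium. They were combined with an exact comparison principle in \cite{Y1} to reach continuous data for a class of SPDEs. For non-simple exclusion, the basic coupling does not preserve the order of height functions. The method of \cite{Y} has been developed for nearest-neighbor speed-change models \cite{Y2,Y3} and for nonlinear SPDEs in infinite volume \cite{Y4}. It relies on errors that are negative powers of $N$, whereas finite variance only gives $\fT(L)\to0$ with no rate.

Several of our tools are classical. We use G\"artner's identity \cite{Ga} and entropy production \cite{GPV}, and we average entropies over windows as in \cite{Fr,LM,DT,Y}. Replacing long asymmetric jumps by nearest-neighbor ones is a form of the cycle argument in \cite{V}; related replacements appear in \cite{GJ,QS}. The decomposition into dyadic levels in Section \ref{sec:comp} follows the truncation method for Sobolev inequalities \cite{BCLS}.

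\subsection{Organization}
\begin{itemize}
\item Section \ref{sec:frame} compares jumps of different lengths and describes the strategy.
\item Section \ref{sec:ent} bounds local entropy production in terms of the height function.
\item Section \ref{sec:reg} derives space-time regularity.
\item Section \ref{sec:comp} proves the key estimate, an approximate comparison principle.
\item Section \ref{sec:proof} proves the three theorems.
\end{itemize}

\subsection{Comments on Notation}
\begin{itemize}
\item We fix a horizon $T\geq1$, take $N$ large, and often drop the superscript $N$. Constants $C,c$ and those in $\lesssim$ depend on the rates, on $T$, and on a parameter $\kappa\geq1$ when one is present.
\item Site $x$ is identified with $X=x/N$, and $\av F=N^{-1}\sum_xF_x$. Inequalities between $\h$ and smooth functions are meant at lattice points. Radii of windows are rounded up to $N^{-1}\Z$.
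\item $\nabla_k$ and $\Delta_k$ are the first and second differences over $k$ sites. Dots and primes on functions are time and space derivatives. We set
\[
\sL=\tfrac12N^2{\textstyle\sum_k}\alpha_k\Delta_k,\qquad \sN\psi=\dot\psi-\sL\psi+\tfrac{\alpha'}2(\psi')^2 .
\]
\item $\|U\|^2=\E U^2$ for a random variable, and $\|W\|^2=\E\av{W^2}$ for a random function of $x$.
\end{itemize}

\section{Microscopic Framework}\label{sec:frame}
\subsection{Quantities of Interest}
Let $F^{y,z}$ be the value of $F$ after the exchange at $y,z$, and let $\partial$ be the derivative under vertical shifts. The generator of $\h$ is $\sG=\sum_k\alpha_k(\sS_k+\gamma_k\sA_k)-\mathfrak v_N\partial$, where
\[
\sS_kF=\tfrac12N^2\sum_y(F^{y,y+k}-F),\qquad \sA_kF=\tfrac14N^{3/2}\sum_y(\eta_{y+k}-\eta_y)(F^{y,y+k}-F).
\]
Put $\Gamma_k(F)=\frac12N^2\sum_y(F^{y,y+k}-F)^2$ and $\Gamma=\sum\alpha_k\Gamma_k$. The map $\h\mapsto-\h$ reverses the signs of the $\gamma_k$. For $\theta=\mu N^{-1/2}\neq0$, checking the four values of $(\eta_x,\eta_{x+1})$ gives G\"artner's identity in the form
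\begin{equation}\label{gartner}
\sA_1e^{\mu\h}=\frac{\sS_1e^{\mu\h}}{N^{1/2}\tanh\theta}-\frac{N^2\Delta_1e^{\mu\h}}{2N^{1/2}\sinh\theta}+N^{3/2}\tanh(\theta/2)\,e^{\mu\h}.
\end{equation}

Given a law of the spins, let $f$ be the mass function of its marginal on $[-rN,rN]$. Let $\fH_r$ be the entropy of that marginal relative to the uniform law, and define
\[
\fD_{y,z}=\sum_\eta\big(\sqrt{f(\eta^{y,z})}-\sqrt{f(\eta)}\big)^2,\qquad \fD_j=\fD_{j,j+1},\qquad \fI_r=N^2\sum_j\fD_j .
\]
These increase with $r$, and $\fI_r\lesssim rN^3$. If $U$ does not depend on $\eta_y,\eta_z$, the Cauchy-Schwarz inequality gives the first bound below. The second is the moving particle lemma, obtained by writing $(y\,z)$ as a product of adjacent transpositions:
\begin{equation}\label{moving}
|\E(\eta_z-\eta_y)U|\le2\fD_{y,z}^{1/2}\|U\|,\qquad \fD_{y,z}\lesssim(z-y)\sum_{y\le j<z}\fD_j .
\end{equation}

We estimate the probability of an event $\mathcal B$ by conditioning on it. Let $\Q=\PP(\cdot|\mathcal B)$ and $K=-\log\PP(\mathcal B)$. For a local function $F_t$ that is Lipschitz in $t$, Jensen's inequality for the associated exponential martingale gives
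\begin{equation}\label{cond}
\E_\Q[F_t-F_s]\le K+\E_\Q\int_s^t(\dot F+e^{-F}\sG e^F).
\end{equation}
If exchanges change $F$ by $O(1)$, then $e^{-F}\sG e^F=\sG F+O(\Gamma(F))$.

Exchanges across a given bond occur at rate $O(N^2)$. By Poisson tail bounds and a union bound, there is an event $\cP$ of probability at least $1-N^{-1}$ on which
\begin{equation}\label{poisson}
|\h_t(X)-\h_s(X)|\lesssim(N^{3/2}|t-s|+N^{-1/2})\log(N+|X|)\qquad\text{for all $X$ and } s,t\le T.
\end{equation}

\subsection{Comparison of Jump Lengths}
\begin{definition}
A \emph{field} in $[-r,r]$ is a family $W_x(\h)$, defined for all real profiles, that vanishes for $|x|>rN$ and depends only on height differences in $[-r,r]$. A field $V\ge0$ is a \emph{modulus} of $W$ if $|W_x(\wt\h)-W_x(\h)|\le N^{-1/2}V_x(\h)$ whenever $\sup|\wt\h-\h|\le2N^{-1/2}$. We write $W^*=|W|+N^{-1/2}V$ and
\[
\sT_k(W)=\tfrac12N^2\sum_y\int_0^1\av{W(\h+s(\h^{y,y+k}-\h))\,(\h^{y,y+k}-\h)}\,ds .
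\]
\end{definition}
Since $\sum_y(\h^{y,y+k}-\h)=\Delta_k\h$, we have the pointwise formula
\begin{equation}\label{pointwise}
\sT_k(W)=\tfrac12N^2\av{W\Delta_k\h}+O(Nk\av V).
\end{equation}
Call $W$ the gradient of $G$ if $W_x=N\partial G/\partial\h_x$. In that case
\begin{equation}\label{grad}
\sS_kG=\sT_k(W),\qquad\Gamma_k(G)\lesssim k^2\av{(W^*)^2},\qquad|\sA_kG|\lesssim kN\av{W^*}.
\end{equation}

\begin{prop}\label{prop:path}
Let $W$ be a field in $[-r,r]$ with modulus $V$. Let $k,k'\le r'N$, $\fI=\fI_{r+r'}$ and $\mathsf t_k(x)=k^{-2}(k-|x|)_+$. For any law of the spins,
\begin{align}
|\E\sT_k(W)|&\lesssim k^2\fI^{1/2}\|W^*\|,\label{pa}\\
|k^{-2}\E\sT_k(W)-k'^{-2}\E\sT_{k'}(W)|&\lesssim\fI^{1/2}\big(\|(\mathsf t_k-\mathsf t_{k'})*W\|+N^{-1/2}\|V\|\big).\label{pb}
\end{align}
If $W$ is the gradient of $G$, then
\begin{equation}\label{pc}
\Big|\E\Big[\sum_{k\geq1}\alpha_k\gamma_k\sA_kG-\alpha'\sA_1G\Big]\Big|\lesssim N^{-1/2}\fI^{1/2}\|W^*\|+\frac{\fT(r'N)}{r'}\E\av{W^*}.
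\end{equation}
\end{prop}
\begin{proof}
Fix $z=y+k$ and $\eta$ with $(\eta_y,\eta_z)=(+,-)$. Apply the transpositions $(y,y+1),\dots,(z-1,z)$, followed by $(z-2,z-1),\dots,(y,y+1)$. The result is $\eta^{y,z}$. Each bond $(j,j+1)$ acts nontrivially exactly once: on the way out if $\eta_{j+1}=-$, and on the way back otherwise. Just before it acts, the spins on $[y,z]$ read
\[
\eta^{(j)}=\eta_{y+1}\cdots\eta_j\ {+}\,{-}\ \eta_{j+2}\cdots\eta_{z-1}\,\eta_{j+1},
\]
where the word ends after $+-$ if $j=z-1$. So $\eta\mapsto\eta^{(j)}$ is a bijection onto the configurations with $+-$ on that bond. All profiles along the path lie between $\h^{y,z}$ and $\h$.

Let $\mathscr J_j(U)=\sum(f(\eta^{j,j+1})-f(\eta))U(\eta)$, summed over these configurations. If $|U(\eta)|$ is bounded by both $\bar U(\eta)$ and $\bar U(\eta^{j,j+1})$, then $|\mathscr J_j(U)|\lesssim\fD_j^{1/2}\|\bar U\|$. Each summand of $\sT_k$ is antisymmetric under its exchange. Telescoping $f(\eta^{y,z})-f(\eta)$ along the path therefore gives
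\[
\E\sT_k(W)=N^{1/2}k^2\sum_j\mathscr J_j(U_j),\qquad U_j=(\mathsf t_k*W)_j+O(N^{-1/2}(\mathsf t_k*V)_j).
\]
Here we used that $(k-|x-j|)_+$ intervals $[y,y+k)$ contain both $x$ and $j$. The formula for $U_j$ holds with $W,V$ evaluated at either end of the move. Cauchy-Schwarz in $j$ gives \eqref{pa} and \eqref{pb}.

Let $f_0,\dots,f_k$ be the values of $f$ along the path, and let $G_1,\dots,G_k$ be the increments of $G$. By the bijections,
\[
\E(\sA_k-k\sA_1)G=-\tfrac12N^{3/2}\sum_{y,\eta}\sum_i(f_0+f_k-f_{i-1}-f_i)G_i .
\]
The bracket is $\sum_{l\ne i}\operatorname{sgn}(l-i)(f_l-f_{l-1})$. So the right side equals $\sum_j\mathscr J_j(U_j)$ with $|U_j|\lesssim k^2(\mathsf t_k*W^*)_j$, which is $O(k^2N^{-1/2}\fI^{1/2}\|W^*\|)$. Sum over $k\le r'N$ and use \eqref{grad} for larger $k$.
\end{proof}

\subsection{Strategy}
Suppose that the height and $\int\fI_r\,dt$ are of order one. Proposition \ref{prop:path} then lets us replace $\sG$ by a nearest-neighbor generator, and the sum over $k$ is handled by dominated convergence. Identity \eqref{gartner} then gives the SHE. The main work is to prove these two bounds, each of which depends on the other.

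Roughly, Section \ref{sec:ent} shows that heights of size $\delta R^2$ on a window of size $R$ allow a Dirichlet form of size at most $\delta^3R^5$. Section \ref{sec:comp} shows that a Dirichlet form $\fI$ lets the height cross a barrier at rate at most $\fI^{2/5}$. Since $(\delta^3R^5)^{2/5}=\delta^{6/5}R^2$, the argument closes for small $\delta$. Since $\frac25<\frac12$, it also tolerates the singularity $\fI\approx t^{-2}$ allowed by the entropy bound near $t=0$.

\section{Local Equilibrium Estimates}\label{sec:ent}
\subsection{Entropy Production}
Let $N^{-2}\le\tau\le T$, $R\ge\tau^{1/2}$ and $A\ge1$. Assume that $RN$ exceeds a large constant. Let $\phi$ be a deterministic function on $[0,\tau]\times\R$ with
\begin{equation}\label{ref}
|\phi'|\le\kappa\min\big(N^{1/2},(R+|X|)/\tau\big),\qquad|\phi''|+|\dot\phi+\tfrac{\alpha'}2(\phi')^2|\le\kappa/\tau .
\end{equation}
Define
\[
\cE=\{|\h-\phi|\le A(1+X^2/R^2)\text{ on }[0,\tau]\times\R\},\qquad\fB=(1+A^2\tau/R^2)AR+R^3/\tau .
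\]
Throughout this section, all laws and expectations refer to $\Q=\PP(\cdot|\mathcal B)$ for an event $\mathcal B\subseteq\cE$, and $K=-\log\PP(\mathcal B)$.

\begin{prop}\label{prop:ent}
For any initial law, $\ \sup_{t\le\tau}t\,\fH_{8R}(t)+\int_0^\tau t\,\fI_{8R}(t)\,dt\lesssim(1+K/A)\fB$.
\end{prop}

We work on all windows $r=2^jR$, $j\geq0$, at once. Put $n=rN$ and
\[
A_r=Ar^2/R^2,\quad\Theta_r=1+A_r^2\tau/r^2,\quad\fB_r=\Theta_rA_rr+r^3/\tau,\quad\fJ_r=\int_0^\tau t\fI_r\,dt,\quad\fI'=\fI_{8r}+r/\tau^2.
\]
Note that $\tau\lesssim r$. Let $p_x=N^{1/2}(\phi_x-\phi_{x-1})$, and define
\[
\wt\fM_r=\sum_{|x|\le4n}\|\E[\eta_x|\eta_{-5n},\dots,\eta_{x-1}]-p_x\|^2+\sum_{|x|\le4n}\|\E[\eta_x|\eta_{x+1},\dots,\eta_{5n}]-p_x\|^2 .
\]
Let $\fM_r$ be the same quantity with $p=0$. Then $\fM_r\lesssim\wt\fM_r+r^3/\tau^2$. By Jensen's inequality, conditioning on fewer spins decreases each term.

The first ingredient relates nearest-neighbor correlations to squares of conditional means.

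\begin{lemma}\label{lem:corr}
Let $a\ge-5n$, and let $\mathcal F_x$ be generated by $\eta_a,\dots,\eta_x$. Put
\[
m_x=\E[\eta_x|\mathcal F_{x-1}],\qquad m_x'=\E[\eta_{x+1}|\mathcal F_{x-1}],\qquad d_x=m_{x+1}-m'_x.
\]
Let $0\le\chi\le1$ be supported in $(a,5n)$ with $|\nabla_1\chi|\lesssim1/n$, and let $\fN=\sum\chi_x\|m_x-p_x\|^2$. Then
\begin{gather}
N\sum\chi_x^2\|d_x\|^2\lesssim(\fN+1)/r+(\fN\fI')^{1/2},\label{incr}\\
\sum\chi_x\big|\E(\eta_x-p_x)(\eta_{x+1}-p_{x+1})-\|m_x-p_x\|^2\big|\le\tfrac12\fN+C+C(r^2\fI')^{1/3}.\label{corr}
\end{gather}
The same holds with $p=0$.
\end{lemma}

The second says that these squares make the height move, so that they are controlled on $\cE$. The third is the entropy balance.

\begin{lemma}\label{lem:diss}
We have $\int_0^\tau\wt\fM_r\,dt\lesssim(A_r+K)r+(r^2\tau\fJ_{8r})^{1/3}$.
\end{lemma}

\begin{lemma}\label{lem:flux}
For every $\epsilon>0$, if $RN$ is large enough depending on $\epsilon$, then
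\[
\sup_{t\le\tau}t\fH_r(t)+\fJ_r\le\epsilon\fJ_{8r}+C_\epsilon\Big[(1+K)r+\frac{r^3}\tau+\int_0^\tau\Big(\Theta_r\wt\fM_r+\sum_{j\ge0}2^{-7j/2}\fM_{2^jr}\Big)dt\Big].
\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop:ent}}
The number $\Xi=\sup_r\fJ_r/\fB_r$ is finite, because $\fI_r\lesssim rN^3$. Put $\varkappa=1+K/A+\Xi^{1/3}$. We have $\fB_{8r}\le8^5\fB_r$. Also $\Theta_r\tau\lesssim A_r^2$, which gives $(r^2\tau\fB_r)^{1/3}\lesssim\fB_r/\Theta_r$. Lemma \ref{lem:diss} therefore yields
\[
\Theta_r\int_0^\tau\wt\fM_r\lesssim\varkappa\fB_r,\qquad\int_0^\tau\fM_{2^jr}\lesssim\varkappa\,8^j(A_rr+r^3/\tau)\le\varkappa\,8^j\fB_r .
\]
Lemma \ref{lem:flux} with $\epsilon=8^{-6}$ now gives $\Xi\le\Xi/8+C\varkappa$. Hence $\Xi\lesssim1+K/A$. One more use of Lemma \ref{lem:flux}, with $r=8R$, finishes the proof. \qed

\subsection{Proofs of Technical Estimates}
\begin{proof}[Proof of Lemma \ref{lem:corr}]
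Write $\wt m_x=m_x-p_x$ and $s_x=2\fD_x^{1/2}+|p_{x+1}-p_x|$. By \eqref{moving}, $\|m'_x-p_{x+1}-\wt m_x\|\le s_x$. By \eqref{ref}, $\sum_{|x|\le5n}s_x^2\lesssim\min(n,\fI'/N^2)$. Orthogonality gives
\[
\|d_x\|^2=\|\wt m_{x+1}\|^2-\|m'_x-p_{x+1}\|^2\le\|\wt m_{x+1}\|^2-\|\wt m_x\|^2+2s_x\|\wt m_x\| .
\]
Multiply by $\chi_x^2$ and sum by parts, using $|\chi_x^2-\chi_{x-1}^2|\lesssim\chi_x/n+n^{-2}$. This proves \eqref{incr}. Next,
\begin{equation}\label{prod}
\E[(\eta_x-p_x)(\eta_{x+1}-p_{x+1})|\mathcal F_{x-1}]=\wt m_x(m'_x-p_{x+1})+\E[\eta_xd_x|\mathcal F_{x-1}] .
\end{equation}
So the left side of \eqref{corr} is at most a constant times
\[
\big(\fN{\textstyle\sum}s_x^2\big)^{1/2}+\big(\fN+1+r(\fN\fI')^{1/2}\big)^{1/2}.
\]
Since $\sum s_x^2\lesssim n^{2/3}(\fI'/N^2)^{1/3}=(r^2\fI')^{1/3}$, Young's inequality gives \eqref{corr}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:diss}]
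Let $\chi$ be a smooth cutoff at scale $r$, equal to $1$ near $[-4r,4r]$ and supported in $(-5r,5r)$. Put $w=\h-\phi$ and $\wt\eta_x=\eta_x-p_x=N^{1/2}(w_x-w_{x-1})$. On $\cE$, summation by parts and \eqref{ref} give
\begin{gather*}
\av{\chi\sL\h}=\av{w\sL\chi}+\av{\chi\sL\phi}=O(A_rr/\tau),\\
\sA_1\av{\chi\h}=\tfrac12\sum\chi_x(1-\eta_x\eta_{x+1})=\tfrac12\av{\chi(N-(\phi')^2)}-\tfrac12\sum\chi_x\wt\eta_x\wt\eta_{x+1}+O(A_rr/\tau).
\end{gather*}
The error in \eqref{pc} with $r'=r$ is $O(1+(r\fI_{8r}/N)^{1/2})$. This is $O(1+(r^2\fI')^{1/3})$, because $\fI_{8r}\lesssim rN^3$. Hence
\[
\E(\partial_t+\sG)\av{\chi w}=-\tfrac{\alpha'}2\sum\chi_x\E\wt\eta_x\wt\eta_{x+1}+O\big(A_rr/\tau+(r^2\fI')^{1/3}\big).
\]
Apply \eqref{cond} to $F=\operatorname{sgn}(\alpha')r^{-1}\av{\chi w}$, for which $|F|\lesssim A_r$ and $\Gamma(F)\lesssim1/r$. We obtain
\[
\int_0^\tau\sum\chi_x\E\wt\eta_x\wt\eta_{x+1}\,dt\le C(A_r+K)r+C\int_0^\tau(r^2\fI')^{1/3}dt .
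\]
By \eqref{corr} and its mirror image, the same bound holds for $\int\wt\fM_r$. H\"older's inequality bounds the last integral by $Cr+C(r^2\tau\fJ_{8r})^{1/3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
Write $\fI=\fI_{8r}$ and $\fM=\fM_r$. Let $\Av$ be the average over intervals $\Lambda=[a,b]$ with $-a,b\in(n,2n]$. Let $f_\Lambda$ be the density of the marginal on $\Lambda$ relative to the uniform law. It is Lipschitz in time, because $\Q\le e^K\PP$. We may assume that it is positive. Indeed, mixing $\Q$ with the stationary process preserves \eqref{cond}, and the mixture can be removed after Step 2, whose bounds are continuous in the marginals.

\emph{Step 1: the entropy balance.} Apply \eqref{cond} to $F_t=\frac t{4\tau}\Av\log f_\Lambda$. Call a pair of sites at distance $k$ \emph{interior} if both sites lie in $\Lambda$, and \emph{boundary} if exactly one does. It is a boundary pair for a fraction at most $\mathsf w=\min(1,k/n)$ of the intervals. Let $z$ be the change of $\log f_\Lambda$ under its exchange, and let $\Phi_{\mathsf w}(z)=\frac2{\mathsf w}(e^{\mathsf wz/2}-1)$. By $e^{u+v}\le\frac12(e^{2u}+e^{2v})$ and Jensen's inequality,
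\[
4\tau(e^{F^{x,y}-F}-1)\le t\Av[\Phi_1(z)\mathbf 1_{\rm interior}+\Phi_{\mathsf w}(z)\mathbf 1_{\rm boundary}].
\]
Put $\gamma=N^{-1/2}\gamma_k$, and factor $\frac12N^2\alpha_k$ out of the rate. An interior pair $x<y$ contributes $-\fD_{x,y}-\gamma\E(\eta_y-\eta_x)$, with $\fD$ computed on $\Lambda$. The linear terms telescope. They leave $-\gamma\E\eta_x$ for each right boundary pair $x\in\Lambda$, $y=x+k\notin\Lambda$. Left boundary pairs are mirror images, and we do not discuss them separately.

For a right boundary pair, condition on the spins in $\Lambda\setminus\{x\}$. Let $m,m',\mathsf c$ be the conditional means of $\eta_x,\eta_y,\eta_x\eta_y$. The conditional probabilities of $-+$ and $+-$ are $\mathsf p_\pm=\frac14(1-\mathsf c\pm(m'-m))$. With $z=\log\frac{1+m}{1-m}$, the pair contributes the mean of
\[
J=(1-\gamma)\big[\mathsf p_+\Phi_{\mathsf w}(z)+\mathsf p_-\Phi_{\mathsf w}(-z)\big]+\gamma\big(2\mathsf p_+\Phi_{\mathsf w}(z)-m\big).
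\]
By the chain rule, the entropy on $\Lambda$ is at most $\fM$. Since $\E\,\partial_t\log f_\Lambda=0$, we get
\begin{equation}\label{balance}
t\fH_r(t)+\frac{\alpha_1}2\int_0^ts\fI_r\,ds\le4\tau K+\int_0^t(\fM+s\,\mathrm{Fl})\,ds,\qquad\mathrm{Fl}=\frac{N^2}2\sum_k\alpha_k\Av\sum_{\rm boundary}\E J .
\end{equation}

\emph{Step 2: one boundary pair.} Put $\mathsf d=(\sqrt{\mathsf p_+}-\sqrt{\mathsf p_-})^2$, so that $\E\mathsf d\le\fD_{x,y}$. We claim
\begin{equation}\label{J}
J\le C\big(|m|\mathsf d^{1/2}+\mathsf wm^2+N^{-1/2}(|m|^3+|m\mathsf c|)\big),\qquad J\le C(|mm'|+m^2+N^{-1}).
\end{equation}
By spin reversal we may take $m\ge0$. Then $\mathsf p_+\le\frac12(1-m)$ and
\[
\Phi_{\mathsf w}(-z)\le0\le\Phi_{\mathsf w}(z)\lesssim\frac m{\sqrt{1-m}},\qquad\Phi_{\mathsf w}(z)+\Phi_{\mathsf w}(-z)\le4\mathsf w(\cosh\tfrac z2-1)\lesssim\frac{\mathsf wm^2}{\sqrt{1-m}} .
\]
So the square bracket in $J$ is at most $(\mathsf p_+-\mathsf p_-)_+\Phi_{\mathsf w}(z)+C\mathsf wm^2$. Here $(\mathsf p_+-\mathsf p_-)_+=\frac12(m'-m)_+\le2(\mathsf p_+\mathsf d)^{1/2}$. The factor $2\mathsf p_+\Phi_{\mathsf w}(z)-m$ is always bounded, and for $m\le\frac12$ it equals $-m\mathsf c+m(m'-m)+O(m^3+\mathsf wm^2)$. Separating the cases $m\le\frac12$ and $m>\frac12$ gives \eqref{J}.

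\emph{Step 3: pairs with $k\le n$.} Use the notation of Lemma \ref{lem:corr}, and let $\mathsf c_b=\E[\eta_b\eta_{b+1}|\mathcal F_{b-1}]$. The norm $\|m\|$ is comparable to the Hellinger distance between $f_\Lambda$ and its spin flip at $x$. That flip is the flip at $b$ conjugated by $(x\,b)$. Hence
\begin{equation}\label{flip}
\|m\|\lesssim\|m_b\|+\fD_{x,b}^{1/2}.
\end{equation}
The quantity $\E(|m|^3+|m\mathsf c|)$ is a sum, over the conditioning spins, of a Lipschitz function of four masses. It is therefore Lipschitz in total variation. Applying $(x\,b)(y\ b{+}1)$ shows that it differs from $\E(|m_b|^3+|m_b\mathsf c_b|)$ by $O(\fD_{x,b}^{1/2}+\fD_{b+1,y}^{1/2})$.

There are $k$ pairs crossing $b$. By \eqref{moving}, all the Dirichlet forms above are $O(k\sum_{|j-b|\le k}\fD_j)$, whose average over $b$ is $O(k^2\fI/(nN^2))$. So the pairs with $k\le n$ contribute to $\mathrm{Fl}$ at most a constant times
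\begin{equation}\label{short}
\frac{(\fI\fM)^{1/2}}r+\frac{\fM}{r^2}+\Big(\frac\fI r\Big)^{1/2}+\fI\sum_{k\le n}\frac{\alpha_kk^3}n+\frac{N^{1/2}}r\max_a\sum_{n<b\le2n}\E(|m_b|^3+|m_b\mathsf c_b|).
\end{equation}
The coefficient $\sum_{k\le n}\alpha_kk^3/n$ tends to $0$ as $n\to\infty$. By \eqref{prod} and \eqref{incr} with $p=0$,
\begin{equation}\label{cov}
N^{1/2}\sum_b\E|m_b\mathsf c_b|\lesssim N^{1/2}\sum_b\E|m_b|^3+\fM^{1/2}\big[(\fI/N)^{1/2}+((\fM+1)/r)^{1/2}+(\fM\fI')^{1/4}\big].
\end{equation}

\emph{Step 4: the cubic term.} Let $v=\sup_{|X|\le5r}|\phi'|\lesssim r/\tau$. For $s\geq0$, let $U_b=\operatorname{sgn}(m_b)(|m_b|-N^{-1/2}(v+s))_+$. We always have $\sum_b\|U_b\|^2\le\wt\fM_r$, and $U_b=0$ if $s>N^{1/2}$.

For $CA_r/r\le s\le N^{1/2}$, let $l=\lceil CA_rN/s\rceil\le n$, and let $\bar\eta$ be the average of $\eta_{b+1},\dots,\eta_{b+l}$. On $\cE$ we have $|\bar\eta|\le N^{-1/2}(v+s)$. Hence, by \eqref{moving},
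\[
\|U_b\|^2\le\E(\eta_b-\bar\eta)U_b\lesssim\|U_b\|\Big(l\sum_{b\le j<b+l}\fD_j\Big)^{1/2}.
\]
Thus $\sum_b\|U_b\|^2\lesssim A_r^2\fI/s^2$. Integrating over $s$ gives, for any $s_0\ge CA_r/r$,
\[
N^{1/2}\sum_b\E|m_b|^3\lesssim rv^3+s_0\wt\fM_r+A_r^2\fI/s_0 .
\]
Take $s_0$ to be a large multiple of $A_r^2/r$. By \eqref{cov}, Young's inequality and $r\ge\tau^{1/2}$, the expression \eqref{short} is at most
\[
\epsilon\fI+C_\epsilon\tau^{-1}(\Theta_r\wt\fM_r+r^3/\tau^2+1).
\]

\emph{Step 5: pairs with $k>n$.} The lengths $2^{j-1}n<k\le2^jn$ have $N^2\sum\alpha_k\lesssim\fT(n)4^{-j}r^{-2}$. For each of them, $\sum_x\|m'\|^2\le\fM_{2^jr}$ by Jensen's inequality, and $\Av\sum_x\|m\|^2\lesssim\fM+r^2\fI$ by \eqref{flip}. Use the second bound in \eqref{J}, together with $4^{-j}|mm'|\le2^{-j/2}m^2+2^{-7j/2}m'^2$. The total contribution is at most
\[
C\fT(n)\Big[\fI+r^{-1}+r^{-2}\sum_{j\ge0}2^{-7j/2}\fM_{2^jr}\Big].
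\]
Insert the last two bounds in \eqref{balance} and rename $\epsilon$.
\end{proof}

\section{Stochastic Regularity Estimates}\label{sec:reg}
Keep the setting of Section \ref{sec:ent}, with $R\le N^2$. For $0<\sigma\le\tau$, let $\operatorname{osc}(\varrho)$ be the supremum of $|\h_t(X)-\h_s(Y)|$ over points of $[\sigma,\tau]\times[-R,R]$ with $|t-s|\le\varrho^3$ and $|X-Y|\le\varrho$.

\begin{prop}\label{prop:reg}
There is $C$ such that, with $\Upsilon=(2+A+R+\sigma^{-1})^C$ and for $0<\varrho\le\min(1,R)$,
\[
\PP\big(\cE\cap\cP\cap\{\operatorname{osc}(\varrho)>\Upsilon\varrho^{1/4}+N^{-1/4}\}\big)\le\varrho .
\]
\end{prop}
\begin{proof}
For $\varrho\le1/N$ this follows from \eqref{poisson}. Let $\varrho\ge1/N$, and let $\Q$ be as in Section \ref{sec:ent}. We allow the exponent in $\Upsilon$ to increase from line to line. Under the uniform law, height increments over distance $\varrho$ are sub-Gaussian with variance $\varrho$. The entropy inequality and Proposition \ref{prop:ent} give
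\[
\E_\Q|\h_t(X)-\h_t(Y)|\lesssim(\varrho(1+\fH_{8R}(t)))^{1/2}\le\Upsilon(1+K)\varrho^{1/2}.
\]
Let $\varphi\geq0$ be a smooth bump of width $\varrho$ around $X$ with $\av\varphi=1$. Use summation by parts for $\av{\varphi\sL\h}$. For the asymmetric part use \eqref{pc} and \eqref{corr} with $p=0$, where $\fN\le2\fH_{8R}$ by the chain rule and Pinsker's inequality. This gives
\[
|\E_\Q\sG\av{\varphi\h}|\le\Upsilon\big(\varrho^{-2}+\varrho^{-1}(\fH_{8R}+\fI_{8R}^{1/3})+(\fI_{8R}/\varrho)^{1/2}\big).
\]
The integral of this bound over $[s,t]$ is at most $\Upsilon(1+K)\varrho$. Apply \eqref{cond} to $F=\pm\varrho^{-1/2}\av{\varphi\h}$, which has bounded jumps and $\Gamma(F)\lesssim\varrho^{-2}$. Altogether,
\[
|\E_\Q[\h_t(X)-\h_s(Y)]|\le\Upsilon(1+K)\varrho^{1/2}.
\]
Choosing $\mathcal B=\cE\cap\{\pm(\h_t(X)-\h_s(Y))>u\Upsilon\varrho^{1/2}\}$ shows that this event has probability at most $e^{1-u}$.

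Apply this to neighboring points of the grids of mesh $(\varrho_j^3,\varrho_j)$, where $\varrho_j=2^j/N\le\varrho$, with $u=C\log(\Upsilon/\varrho_j)$. Each grid has at most $\Upsilon\varrho_j^{-4}$ points. Chain through the grids, and use \eqref{poisson} below the finest one.
\end{proof}

\section{Key Estimate: A Comparison Principle}\label{sec:comp}
The functions $\phi,\psi^\pm$ below are deterministic, smooth in $X$ and locally Lipschitz in $t$.

\begin{prop}\label{prop:comp}
Given $T$ and $\kappa$, there is $C_0$ such that the following holds for large $N$. Let
\[
N^{-2}\le\tau\le T,\qquad N^{-1/100}\le\delta\le1,\qquad\vartheta=\tau^{1/100}\delta^{6/5},\qquad C_0\vartheta\le\e\le\min(\kappa\delta,C_0^{-1}).
\]
Let $g(X)\ge\max(\delta^{-3},\tau^{1/2}|X|)$, and let $g^{1/2}$ be $\kappa\tau^{-1/2}$-Lipschitz. Assume that on $[0,\tau]\times\R$:
\begin{enumerate}[label=(\alph*)]
\item $(\phi')^2\le\kappa\min(N,g/\tau)$ and $|\phi''|+|\dot\phi+\frac{\alpha'}2(\phi')^2|\le\kappa/\tau$;
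\item $\pm\sN\psi^\pm\ge0$, $\ |\psi^+-\psi^-|\le\e g$ and $|\psi^\pm-\phi|\le\kappa\delta g$;
\item $|\dot\psi^\pm|+|\partial_X\psi^\pm|^2\le\kappa g/\tau$, $\ \pm\dot\psi^\pm\ge-\kappa N^{8/5}$, and $|\partial_X^j\psi^\pm|\le\kappa\delta^{6/5}(g/\tau)^{j/2}$ for $j=2,3$.
\end{enumerate}
If $\psi_0^-\le\h_0\le\psi_0^+$, then with probability at least $1-C_0\tau/\inf g-N^{-1}$,
\[
\psi^--C_0(\e+\vartheta g)\le\h\le\psi^++C_0(\e+\vartheta g)\qquad\text{on }[0,\tau]\times\R .
\]
\end{prop}

The proof tracks a soft maximum of $\h-\psi$. Let $\zeta$ be a smooth cutoff at scale $R\geq2/N$, equal to $1$ on $[-3R,3R]$ and supported in $[-4R,4R]$. Let $\psi$ have at most quadratic growth, with $|\partial_X^j\psi|\le S_j$ on $[-5R,5R]$ for $j=1,2,3$. Define
\[
G=\mu^{-1}\log\av{\zeta^2e^{\mu(\h-\psi)}},\qquad\rho=e^{\mu(\h-\psi-G)},\qquad\pi=\zeta^2\rho .
\]
Then $\pi$ is the gradient of $G$. It is a field with $\av\pi=1$, and it has modulus $C\mu\pi$ if $\mu\le N^{1/2}$.

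\begin{lemma}\label{lem:soft}
There are constants $\mu_0,C_1\geq1$ with the following property. Let $\mu_0\le\mu\le N^{1/10}$, $\mu S_1\le N^{19/20}$ and $P\ge C_1\mu^2+2\kappa/R$. For every law under which $\rho\le\kappa/R$ on $\{|X|\ge2R\}$,
\[
\E[\mu^{-1}e^{-\mu G}\sG e^{\mu G}]\le\E\av{\pi(\sL\psi-\tfrac{\alpha'}2(\psi')^2)}+C\,\Err,
\]
where
\[
\Err=\frac{P^2+S_2+S_1/R}\mu+\frac{\mu^5\fI_{5R}}{P^3}+S_3\Big(\frac{\mu^2}{P^2}+\frac1N\Big)+\frac{S_1^2+S_2}{N^{1/20}} .
\]
\end{lemma}

The main input for this lemma is a bound on the symmetric jumps, valid at all lengths.

\begin{lemma}\label{lem:layer}
In the same setting, let $\wt\alpha_k\ge0$ satisfy $\wt\alpha_1\ge\alpha_1/2$ and $\sum k^2\wt\alpha_k\le2\alpha$. Then
\[
\E\sum_k\wt\alpha_k\sS_kG\le\frac{N^2}2\sum_k\wt\alpha_k\E\av{\pi\Delta_k\psi}-\frac c\mu\E\av{\pi^3}+C\,\Err .
\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop:comp}}
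For $y\ge\inf g$, let $\cE_y$ be the event that $\psi^--2\e\max(g,y)\le\h\le\psi^++2\e\max(g,y)$ on $[0,\tau]\times\R$. We claim that on $\cE_y\cap\cP$, outside an event of probability $C\tau/y$,
\begin{equation}\label{claim}
\h\le\psi^++C_*(\e+\vartheta y)\qquad\text{on }[0,\tau]\times\{g\le y\},
\end{equation}
with $C_*$ independent of $C_0$. The matching lower bound follows by $\h\mapsto-\h$.

Assume the claim. Take $y=2^jy_0$ with $j\geq0$ and $y_0=\max(\inf g,2C_*)$. If $C_0\ge2C_*$, the error in \eqref{claim} is at most $\e y$. So $\cE_y$ and the two bounds imply $\cE_{y/2}$. On $\cP$, the event $\cE_y$ holds for all large $y$, by \eqref{poisson} and (c). Downward induction gives \eqref{claim} for every $j$, which proves the proposition.

It remains to prove \eqref{claim}. We use repeatedly that $\vartheta\ge N^{-1/30}$ and $\delta^{6/5}y\ge y^{3/5}\geq1$.

\emph{Step 1: reduction to finitely many points.} For $t\le yN^{-7/4}$, \eqref{poisson} and (c) give $\h-\psi^+\le CN^{-1/10}y$ on $\{g\le y\}$, which suffices. So consider $t\in[\sigma,2\sigma]$, where $\sigma=2^{-i}\tau\ge\frac12yN^{-7/4}$ and $i\geq1$. In particular $y/\tau\lesssim N^{7/4}$. Put $L=\log(4Ty/\sigma)$.

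Translate any lattice point of $\{g\le y\}$ to the origin. On $\cE_y$ we then have
\begin{equation}\label{apriori}
|\h-\psi^+|\lesssim\e(y+X^2/\tau),\qquad|\h-\phi|\lesssim\delta(y+X^2/\tau).
\end{equation}
So Sections \ref{sec:ent} and \ref{sec:reg} apply with $R=e^{C_2}(\tau y)^{1/2}$ and $A=C\delta y$, where $C_2$ is fixed in Step 2. Since $\delta^3y\ge1$, we have $\fB\lesssim\delta^3y^{5/2}$.

Take $\varrho=e^{-CL}$ with $C$ large, and apply Proposition \ref{prop:reg} in $O(y/\tau)$ windows covering $\{g\le y\}$. Outside an event of probability $\sigma/y$, the oscillation of $\h-\psi^+$ at scale $(\varrho^3,\varrho)$ is $O(\vartheta)$. It therefore suffices to treat the points of a net of size $e^{O(L)}$, each with failure probability $e^{-K}$, where $K$ is a large multiple of $L$. Fix such a point, say $(t,0)$.

\emph{Step 2: a localizing barrier.} Let $\Omega$ be smooth, even and nondecreasing on $[0,\infty)$, with $\Omega=0$ on $[-1,1]$ and $\Omega(u)=u^2$ for $|u|\ge2$. Set
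\[
\psi=\psi^++\Sigma,\qquad\Sigma_s(X)=C_3\e y\,\Omega(X/r_s),\qquad r_s=(\tau y)^{1/2}e^{C_2(1-s/\tau)} .
\]
Then $\dot\Sigma=C_2|X||\Sigma'|/\tau$ and $|\sL\Sigma|\lesssim C_3\e/\tau$. Where $\Sigma'\ne0$ we have $|\partial_X\psi^+|\lesssim|X|/\tau$, with a constant independent of $C_2,C_3$. Also $|\Sigma'|\le|X|/\tau$ once $C_0$ is large compared with $C_3$. So we can fix $C_2$ such that $\dot\Sigma$ dominates the cross terms in $\sN\psi$, and then $\sN\psi\ge-CC_3\e/\tau$.

Next choose $C_3$ large. By \eqref{apriori}, the values of $\h-\psi$ on $\{|X|\ge2R\}$ are then below its minimum on $\{|X|\le(\tau y)^{1/2}\}$. Hence $\rho\le C/R$ on $\{|X|\ge2R\}$, as Lemma \ref{lem:soft} requires. We may take $S_1\asymp(y/\tau)^{1/2}\lesssim N^{7/8}$, and $S_j\asymp\delta^{6/5}(y/\tau)^{j/2}$ for $j=2,3$.

\emph{Step 3: the soft maximum.} Let $\mathcal B\subseteq\cE_y$ have probability at least $e^{-K}$, and condition on it. Since $A\geq y^{2/3}$, Proposition \ref{prop:ent} gives
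\[
\int_0^\tau s\fI_{5R}\,ds\lesssim B:=\delta^3y^{5/2}\log(4T/\sigma).
\]
Choose $\mu=\mu_0(T/\sigma)^{1/50}\lesssim N^{7/200}$. At time $s$, choose $P=C_1\mu^2+C/R+B^{1/5}\sigma^{-1/15}s^{-1/3}$. Then
\begin{align*}
\int_0^t\Big(\frac{P^2}\mu+\frac{\mu^5\fI_{5R}}{P^3}\Big)ds&\lesssim\sigma\mu^3+\mu^{-1}+\mu^5B^{2/5}\sigma^{1/5},\\
\int_0^tS_3\Big(\frac{\mu^2}{P^2}+\frac1N\Big)ds&\lesssim\delta^{6/5}y\,(y/\sigma)^{1/2}\big(\mu^2y^{-3/5}\sigma^{4/5}+N^{-1}\big).
\end{align*}
The other terms of $\Err$ integrate to $O(\mu^{-1}\delta^{6/5}y+N^{-1/20}y)$. All of these quantities are $O(\vartheta y)$, and so is $L/\mu$.

Now $\dot G=-\av{\pi\dot\psi}$ and $G_0\le CL/\mu$. So \eqref{cond} with $F=\mu G$, together with Lemma \ref{lem:soft}, gives $\E_\Q G_t\le C(\e+\vartheta y)$. Consequently the event $\cE_y\cap\{G_t>C(\e+\vartheta y)\}$ has probability less than $e^{-K}$. Finally,
\[
\min_{|X|\le\varrho}(\h_t-\psi_t^+)\le G_t+\mu^{-1}\log(1/\varrho).
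\]
With Step 1 and a sum over $\sigma$, this proves \eqref{claim}. \qed

\subsection{Proofs of Technical Estimates}
\begin{proof}[Proof of Lemma \ref{lem:layer}]
Write $\fI=\fI_{5R}$ and $P_i=2^iP$. Decompose $\pi=\sum_{i\ge0}W^i$, where
\[
W^0=\zeta^2\min(\rho,P),\qquad W^i=\zeta^2(\min(\rho,P_i)-P_{i-1})_+\quad(i\ge1).
\]
These fields have moduli $V^0=C\mu\pi\mathbf 1_{\rho\le2P}$ and $V^i=C\mu\pi\mathbf 1_{P_i/4\le\rho\le2P_i}$. Moreover $\sS_kG=\sum_i\sT_k(W^i)$. Note that $\zeta=1$ wherever $\rho>\kappa/R$.

\emph{Step 1: a pointwise bound.} We claim
\begin{equation}\label{cacc}
\nabla_kW^i\,\nabla_k\log\rho\ge\frac{(\nabla_kW^i)^2}{4P_i}-\mathbf 1_{i=0}\frac CR(\nabla_k\zeta)^2 .
\end{equation}
For $i\ge1$, $W^i$ is a nondecreasing $P_i$-Lipschitz function of $\log\rho$, and the claim follows. For $i=0$, label the two points so that $\rho_1\ge\rho_2$. Put $z=\log(\rho_1/\rho_2)$ and $u_j=\min(\rho_j,P)$. Then
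\[
W^0_1-W^0_2=\zeta_1^2(u_1-u_2)+u_2(\zeta_1^2-\zeta_2^2),\qquad0\le u_1-u_2\le Pz .
\]
If $\zeta_1\ne\zeta_2$, then $u_2\le\kappa/R$. So $(W^0_1-W^0_2)^2\le2P\zeta_1^2(u_1-u_2)z+CR^{-2}(\zeta_1-\zeta_2)^2$. If $\zeta_1<\zeta_2$, then $u_j=\rho_j$ and $u_2z\le u_1-u_2\le\kappa/R$. In that case Young's inequality gives
\[
u_2z(\zeta_2^2-\zeta_1^2)\le\tfrac12\zeta_1^2(u_1-u_2)z+CR^{-1}(\zeta_1-\zeta_2)^2.
\]
These bounds prove \eqref{cacc}. Now $\h=\psi+G+\mu^{-1}\log\rho$, so \eqref{pointwise} and summation by parts give
\begin{equation}\label{Tk}
\sT_k(W^i)\le\frac{N^2}2\av{W^i\Delta_k\psi}-\frac{N^2\av{(\nabla_kW^i)^2}}{8\mu P_i}+CNk\av{V^i}+\mathbf 1_{i=0}\frac{Ck^2}{\mu R^2}.
\end{equation}

\emph{Step 2: replacing short jumps by longer ones.} The term $Nk\av{V^i}$ is affordable only for large $k$. Define
\[
n_i=\lceil C_1\mu^2N/P_i^2\rceil,\qquad\ell_i=n_i/N\le R,\qquad\mathcal Q_i=\frac1{\ell_i^2n_i}\sum_{k\le n_i}\av{(\nabla_kW^i)^2}.
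\]
The triangle inequality, averaged over an intermediate shift, gives for all $k$
\begin{equation}\label{shift}
\av{(\nabla_kW^i)^2}\lesssim(\ell_i+k/N)^2\mathcal Q_i .
\end{equation}
Let $n_i\ge2$ and $k\le n_i$. Compare $k$ with every $k'\le n_i$ by \eqref{pb}, and average with weights proportional to $k'^2$. By \eqref{shift} and $\|V^i\|^2\lesssim\mu P_i\E\av{V^i}$, the error is at most
\[
C\fI^{1/2}\big(\ell_i(\E\mathcal Q_i)^{1/2}+N^{-1/2}\|V^i\|\big)\le\frac{\E\mathcal Q_i}{16\mu P_i}+\frac{\E\av{V^i}}{\ell_i}+C\mu P_i\ell_i^2\fI .
\]
Then apply \eqref{Tk} to each $k'$. If $n_i=1$ or $k>n_i$, apply \eqref{Tk} directly. In every case,
\begin{multline}\label{onelayer}
k^{-2}\E\big[\sT_k(W^i)-\tfrac12N^2\av{W^i\Delta_k\psi}\big]\le-\mathbf 1_{k\le n_i}\frac{\E\mathcal Q_i}{16\mu P_i}\\
+C\Big(\frac{\E\av{V^i}}{\ell_i}+\mathbf 1_{n_i\ge2}\,\mu P_i\ell_i^2\fI+S_3\ell_0\E\av{W^i}+\frac{\mathbf 1_{i=0}}{\mu R^2}\Big),
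\end{multline}
with $C$ independent of $C_1$.

\emph{Step 3: summing the levels.} The last three terms in \eqref{onelayer} sum over $i$ to $O(C_1^2\Err)$. Also
\begin{equation}\label{cost}
\sum_i\av{V^i}/\ell_i\lesssim(C_1\mu)^{-1}(P^2+\av{\pi^3}).
\end{equation}
Let $i\ge1$ and $W^i\ne0$. Since $\av\pi=1$, the support of $W^i$ has at most $2N/P_i$ sites. Thus $P_i\le2N$ and $\ell_i\le3/P_i$. By Cauchy-Schwarz,
\[
\sum_{k\ge1}\sum_xW^i_xW^i_{x+k}\le\frac N{P_i}\sum_x(W_x^i)^2 .
\]
So some $k\le\lceil2N/P_i\rceil$ has $\av{(\nabla_kW^i)^2}\ge\av{(W^i)^2}$. By \eqref{shift}, $\mathcal Q_i\gtrsim P_i^2\av{(W^i)^2}$. Hence
\[
\sum_{i\ge1}\mathcal Q_i/P_i\gtrsim\sum_{i\ge1}P_i^3\av{\mathbf 1_{\rho\ge P_i}}\gtrsim\av{\pi^3\mathbf 1_{\pi\geq2P}}\geq\av{\pi^3}-4P^2 ,
\]
with constants independent of $C_1$. Multiply \eqref{onelayer} by $\wt\alpha_kk^2$ and sum over $i$ and $k$. For $C_1$ large, the negative term coming from $k=1$ absorbs the multiple of $\av{\pi^3}$ in \eqref{cost}.
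\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:soft}]
By \eqref{grad}, $\mu^{-1}e^{-\mu G}\sG e^{\mu G}=\sG G+O(\mu\av{\pi^2})$. The same holds with $\sS_1$ or $\sA_1$ in place of $\sG$. Sum \eqref{gartner} against $\varphi=\zeta^2e^{-\mu\psi}$, and move $\Delta_1$ onto $\varphi$. The quantity $N^2\Delta_1\varphi$ is an average, over distance $1/N$, of
\[
\varphi''=e^{-\mu\psi}\big[\zeta^2(\mu^2(\psi')^2-\mu\psi'')+(\zeta^2)''-2\mu\psi'(\zeta^2)'\big].
\]
Over this distance $e^{-\mu\psi}$ changes by a factor $1+O(N^{-1/20})$. Derivatives of $\zeta$ occur only where $\rho\le\kappa/R$. Also $\alpha'\mu^{-1}N^{3/2}\tanh(\theta/2)=\mathfrak v_N+O(\mu^2)$. Therefore
\[
\alpha'\sA_1G-\mathfrak v_N=\frac{\alpha'\sS_1G}{N^{1/2}\tanh\theta}-\frac{\alpha'}2\av{\pi(\psi')^2}+O(\mu\av{\pi^2}+\Err).
\]
The coefficient of $\sS_1G$ is $O(1/\mu)$. Add it to $\alpha_1$ and apply Lemma \ref{lem:layer}, which is allowed if $\mu_0$ is large. The resulting change in $\sL\psi$ is $O(S_2/\mu)$.

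Two errors remain, and both are absorbed by $c\mu^{-1}\E\av{\pi^3}+C\Err$. First, for any $\epsilon>0$,
\[
\mu\av{\pi^2}\le\mu\av{\pi^3}^{1/2}\le\epsilon\mu^{-1}\av{\pi^3}+C_\epsilon\mu^3,
\]
and $\mu^3\le P^2/\mu$. Second, we must replace $\sum\alpha_k\gamma_k\sA_k$ by $\alpha'\sA_1$. If $P^2\ge\mu N$, this costs $O(N)=O(P^2/\mu)$ by \eqref{grad}. Otherwise use \eqref{pc} with $r'=R$. The cost is at most
\[
CN^{-1/2}\fI_{5R}^{1/2}(\E\av{\pi^3})^{1/4}+C/R\le\epsilon\mu^{-1}\E\av{\pi^3}+C_\epsilon\mu^{1/3}(\fI_{5R}/N)^{2/3}+CP^2/\mu .
\]
Since $P^2<\mu N$, we have $\mu^{1/3}(\fI_{5R}/N)^{2/3}\le(P^2/\mu)^{1/3}(\mu^5P^{-3}\fI_{5R})^{2/3}\le\Err$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:wedge}}\label{sec:proof}
By symmetry we assume $\lambda>0$. Passing to subsequences, using Skorokhod's representation and conditioning, we may assume that the initial data are deterministic. Let $\mathsf H_t$ be the centered Gaussian density of variance $\alpha t$. The next result reduces each theorem to height bounds. Its proof is at the end of the section.

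\begin{prop}\label{prop:id}
Suppose that $\sup_{[\sigma,T]\times\R}|\h^N|/(1+X^2)$ is tight for every $\sigma>0$. Then $\h^N$ is tight on $(0,T]\times\R$, with continuous limit points. Let $\bZ=e^{-\lambda\h}$ be a limit point, and suppose that for all $q,\sigma>0$:
\begin{enumerate}[label=(\roman*)]
\item $e^{-qX^2}\bZ$ is almost surely bounded on $[\sigma,T]\times\R$;
\item as $t\downarrow0$, $\bZ_t\to\bZ_0$ vaguely in probability, and $\int e^{-qX^2}\bZ_t\,dX$ is tight.
\end{enumerate}
Then $\bZ$ has the law of the solution of \eqref{SHE} with initial data $\bZ_0$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\tau\le\tau_*$, where $\tau_*$ is a small constant, and put $\e=\tau^{1/200}$. Suppose that $|\h_0-h_*|\le a+qX^2$ for constants $h_*,a,q$ with $q\tau\le\e$. The functions
\[
\psi^\pm=h_*\pm\big(a+2\alpha qt+q(1+t/\tau)X^2\big)
\]
satisfy $\pm\sN\psi^\pm\ge0$ on $[0,\tau]$. Apply Proposition \ref{prop:comp} with $\phi=h_*$, $\delta=1$ and $g=M+\e^{-1}(2a+4\alpha q\tau+4qX^2)$, where $M\ge\max(1,1/q)$. With probability at least $1-C\tau/M-N^{-1}$,
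\begin{equation}\label{step}
|\h_t-h_*|\le2a+3qX^2+CM\tau^{1/200}\qquad(t\le\tau).
\end{equation}

First take $\tau=\tau_*$ and $h_*=0$, and iterate \eqref{step} $\lceil T/\tau_*\rceil$ times, starting from an arbitrarily small $q$. Since $M$ is arbitrary, $\sup_{[0,T]\times\R}(|\h^N|-qX^2)$ is tight for every $q>0$.

Next fix $a>0$ and a compact interval. For some $q$ and all large $N$, we have $|\h^N_0(X)-\h_0^N(X_0)|\le a+q(X-X_0)^2$ for all $X$ and all $X_0$ in that interval. Apply \eqref{step} around each point of a net of mesh $(a/q)^{1/2}$, and let $\tau\to0$. This shows that $\sup_{t\le\tau}|\h^N_t-\h^N_0|\to0$ locally uniformly in probability, as $N\to\infty$ and then $\tau\to0$. Proposition \ref{prop:id} now gives the convergence.

For the converse, let $Y_t=N^{-1/2}\sum_x\varphi(x/N)\eta_{t,x}$ with $0\neq\varphi\in C_c^\infty(-1,1)$. The uniform law is invariant. The symmetric part $\sS=\sum\alpha_k\sS_k$ of the generator acts on $Y$ by $\varphi\mapsto\sL\varphi$. For $u>0$ and $F=(u-\sG)^{-1}Y$, we have $\E YF=\E F(u-\sS)F$. So Cauchy-Schwarz gives
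\[
\int_0^\infty ue^{-ut}\E[Y_0Y_t]\,dt=u\E YF\le u\,\E Y(u-\sS)^{-1}Y=u\av{\varphi\,(u-\sL)^{-1}\varphi}.
\]
If $\alpha=\infty$, the symbol $N^2\sum\alpha_k(1-\cos(kp/N))$ of $-\sL$ tends to infinity for each $p\ne0$, by Fatou's lemma. So the right side tends to $0$ for every $u$. Tightness and the bounded fourth moments of $Y_t$ would give $\lim_{\tau\to0}\limsup_N\sup_{t\le\tau}\E(Y_t-Y_0)^2=0$. For large $u$, the left side would then stay above $\frac12\int\varphi^2$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:wedge}}
\emph{Step 1: the deterministic profile.} Let $\phi_t=-\lambda^{-1}\log(\mathsf H_t*\bZ_0^N)$. Then $\dot\phi=\frac\alpha2\phi''-\frac{\alpha'}2(\phi')^2$ and $|\phi'|\le N^{1/2}$. Put $\mathsf x=X/\sqrt{\alpha t}$ and $\beta=\lambda\sqrt{\alpha Nt}$. We have $\alpha't\phi''=1-\mathrm{Var}$, where $\mathrm{Var}$ is the variance of the density proportional to $e^{\mathsf xu-u^2/2-\beta|u|}$. Higher derivatives of $\phi$ are given by higher cumulants.

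This density is a log-concave perturbation of the standard Gaussian. By the Brascamp-Lieb inequality, its central absolute moments are at most the Gaussian ones. For $\beta\le1$ it is a Gaussian tilted by a $\beta$-Lipschitz potential, so $\mathrm{Var}=1+O(\beta)$. For $\beta\geq1$ and $|\mathsf x|\le\beta/2$, its second moment is $O(\beta^{-2})$. So $\phi$ is even and convex, and
\begin{equation}\label{phi}
|\partial_X^j\phi|\lesssim t^{-j/2}\ \ (j=2,3,4),\qquad t\phi''\lesssim\beta,\qquad\alpha't\phi''=1+O(\beta^{-2})\ \text{ if }|\mathsf x|\le\beta/2 .
\end{equation}

Let $\mathsf e=\sL\phi-\frac\alpha2\phi''$ and $\omega=\sum k^2\alpha_k\min(1,kN^{-1/5})=o(1)$. For $t\ge N^{-8/5}$, \eqref{phi} gives $t|\mathsf e|\lesssim\min(\omega,\beta)$. We also have
\[
t|\mathsf e(t,X)-\mathsf e(t,0)|\lesssim(1+|\mathsf x|)/\beta .
\]
It suffices to check this for $\beta\ge1$ and $|\mathsf x|\le\beta/4$. For $k/N\le\sqrt{\alpha t}\beta/4$, use the last formula in \eqref{phi}. For larger $k$, the function $N^2k^{-2}\Delta_k\phi$ is $CN/(kt)$-Lipschitz.

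Finally, \eqref{phi} and convexity give $\min(|\mathsf x|,\beta)\lesssim1+t^{1/2}|\phi'|$. Set
\[
\wt\phi_t=\phi_t-\int_t^1\mathsf e(s,0)\,ds,\qquad U=(\phi')^2+X^2,\qquad\upsilon_t=\omega\min(\beta,\beta^{-1}).
\]
Taking the geometric mean of the bounds on $\mathsf e$, we obtain
\begin{equation}\label{res}
t|\sN\wt\phi|=t|\mathsf e(t,X)-\mathsf e(t,0)|\lesssim\upsilon_t^{1/2}\big(1+(tU)^{1/2}\big).
\end{equation}

\emph{Step 2: the normalization.} We have $\int_0^1\mathsf e(t,0)\,dt=-\frac12\sum k^2\alpha_kI_k$, where
\[
I_k=\int_0^1\big(\phi_t''(0)-N^2k^{-2}\Delta_k\phi_t(0)\big)dt .
\]
Let $t_k=2k/(\alpha'N^{3/2})$. By \eqref{phi}, the times $t\le1/N$ and $t\ge\max(t_k,1/N)$ contribute $O(1)$. For $1/N\le t\le t_k$, the first term is $(1+O(\beta^{-2}))/(\alpha't)$ and the second is $O(1/t_k)$. Thus, uniformly in $k$,
\[
\alpha'I_k=\log_+\min(kN^{-1/2},N)+O(1).
\]
For fixed $k$ the integrand is $O(\min(\beta/t,kN^{-1}t^{-3/2}))$, so $I_k\to0$. Dominated convergence gives $\lambda\int_0^1\mathsf e(t,0)\,dt=-\mathfrak a_N+o(1)$. We may therefore shift the height so that $\h_0=\wt\phi_0$, and prove convergence of $e^{-\lambda\h}$.

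\emph{Step 3: induction over dyadic times.} Fix a small $\delta_*>0$. For $\tau=2^jN^{-8/5}\le T$, put $\delta=\delta_\tau=\delta_*\tau^{1/1000}+\upsilon_\tau^{1/4}$. Suppose that
\begin{equation}\label{ind}
|\h_\tau-\wt\phi_\tau|\le a_\tau+\delta\tau U_\tau,\qquad a_\tau\le\delta^{-2}.
\end{equation}
For $j=0$ this holds on $\cP$ with $a_\tau=N^{-1/20}$. On $[\tau,2\tau]$, define
\[
\psi^\pm=\wt\phi\pm\big(a_\tau+C\delta(t-\tau)/\tau+\delta\sqrt{\tau t}\,U\big).
\]
By \eqref{phi} and $X\phi'\ge0$,
\begin{gather*}
(\partial_t+\alpha'\phi'\partial_X)U=\alpha\phi'\phi'''+2\alpha'X\phi'\ge-CU^{1/2}\tau^{-3/2},\\
|\sL U|+|U''|\lesssim\tau^{-2}+U^{1/2}\tau^{-3/2},\qquad|U'|\lesssim U^{1/2}/\tau,\qquad|\dot U|\lesssim(\phi')^2/\tau+\tau^{-2}.
\end{gather*}
The derivative of $\sqrt{\tau t}$ contributes at least $\delta U/3$ to $\pm\sN\psi^\pm$. By \eqref{res} and the last display, the negative contributions are $O(\delta/\tau+\delta(U/\tau)^{1/2}+\delta^2U)$. So $\pm\sN\psi^\pm\ge0$ if $C$ is large and $\delta_*$ is small.

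These estimates and \eqref{phi} also give the other hypotheses of Proposition \ref{prop:comp}, with reference $\wt\phi$, $g=\delta^{-3}+\tau U_\tau$ and $\e=C\delta$. Since $\sqrt2\delta+C\delta^{6/5}\le2\delta_{2\tau}$, we recover the first bound in \eqref{ind} at time $2\tau$, with
\[
a_{2\tau}=a_\tau+C\delta+C\tau^{1/100}\delta^{-9/5}.
\]
Summing gives $a_\tau\le o(1)+C\delta_*^{-9/5}\tau^{1/1000}$. This is below $\delta_\tau^{-2}$ for small $\delta_*$, so the induction reaches time $T$. With probability at least $1-C\delta_*^3-o(1)$,
\[
|\h_t-\wt\phi_t|\le o(1)+C\delta_*^{-9/5}t^{1/1000}+\big(o(1)+C\delta_*t^{1/1000}\big)X^2/t\qquad(N^{-8/5}\le t\le T).
\]
For $t>0$ we have $e^{-\lambda\wt\phi_t}\to\mathsf H_t$ and $0\le\phi''\le1/(\alpha't)$. So Proposition \ref{prop:id} applies. With probability at least $1-C\delta_*^3$, a limit point satisfies $\bZ_t\le C_{\delta_*}\mathsf H_{2t}$, and $\bZ_t/\mathsf H_t\to1$ on $\{|X|\le M\sqrt t\}$ as $t\to0$, for every $M$. Since $\delta_*$ is arbitrary, (i) and (ii) hold with $\bZ_0$ the Dirac mass at $0$. \qed

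\subsection{Proof of Theorem \ref{thm:general}}
If (ii) holds, apply it to step data and compare with Theorem \ref{thm:wedge}. This forces $\mathfrak a_N\to0$, and \eqref{aN} gives (i). Now assume (i).

\emph{Step 1: the deterministic profile.} Put $k_0=N^{1/10}$ and $\omega=\fT(k_0)=o(1/\log N)$. Let $\bar\alpha=\alpha-\omega$ and $\bar\lambda=\alpha'/\bar\alpha$. Since $\h_0$ is $N^{1/2}$-Lipschitz, $\bZ_0^N\le C_qN^{1/2}e^{qX^2}$ for all $q>0$. Also $(\bar\lambda-\lambda)\log N\to0$. So $u_0=e^{-\bar\lambda\h_0}$ has the same vague limit as $\bZ^N_0$, and its Gaussian integrals are bounded.

Let $\dot u=\frac{\bar\alpha}2u''$ and $\phi=-\bar\lambda^{-1}\log u$. Then $\dot\phi=\frac{\bar\alpha}2\phi''-\frac{\alpha'}2(\phi')^2$. Fix a small $q$, and take $M\ge1/q$ with $\int e^{-\bar\lambda qY^2}u_0\,dY\le e^{\bar\lambda M}$. For $N^{-8/5}\le t\le1$, define
\[
\Psi=-2M-C-\tfrac1{2\bar\lambda}\log\tfrac1t-3q(1+t)X^2,\qquad d=\phi-\Psi .
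\]
Then $\sN\Psi\le C/t$. The constants in Steps 1--3 do not depend on $q$ or $M$.

Let $Y$ have density proportional to $e^{-(X-Y)^2/2\bar\alpha t}u_0(Y)$. The choice of $M$ gives
\[
\mathbb Ee^{(X-Y)^2/4\bar\alpha t}\le e^{\bar\lambda(d-M-qX^2)}.
\]
So $d\ge M+qX^2$ and $\mathbb E|X-Y|^j\lesssim(td)^{j/2}$ for $j\le4$. The Lipschitz bound on $\h_0$ also gives $\mathbb E|X-Y|^j\lesssim(t^{1/2}+tN^{1/2})^j$. Writing the derivatives of $\phi$ as cumulants, we get
\begin{equation}\label{phi2}
|\partial_X^j\phi|\lesssim(d/t)^{j/2}\ \ (j=1,2,3),\qquad\phi''\le\frac1{\alpha't},\qquad|\phi'''|\lesssim N^{4/5}d/t,\qquad|\dot\phi|\lesssim N^{8/5}.
\end{equation}
In particular $d^{1/2}$ is $Ct^{-1/2}$-Lipschitz and $|\dot d|\lesssim d/t$. Hence, for $v>0$,
\begin{equation}\label{second}
v^{-2}|\phi(X+v)+\phi(X-v)-2\phi(X)|\lesssim t^{-1}\min\big(d,\,1+(td)^{1/2}/v\big).
\end{equation}

\emph{Step 2: approximate barriers.} Let $\nu=1/200$. By \eqref{phi2}, the jumps $k\le k_0$ in $\sL\phi$ give $\frac{\bar\alpha}2\phi''+O(t^\nu d/t)$. The other jumps give at most $C\omega/t$, by the upper bound on $\phi''$. So
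\[
\sN\phi\ge-C(\omega+t^\nu d)/t .
\]

For the opposite inequality we average over the long jumps. Let $\mathsf J$ start at $0$ and, at time $s$, jump by each of $\pm k/N$ at rate $\frac12N^2\alpha_k$ for $k_0<k\le Ns^{1/2-\nu}$. Put $\bar\phi_t(X)=\mathbb E\phi_t(X+\mathsf J_t)$. We have $\mathbb E\mathsf J_t^2\le\omega t$ and $\mathbb E|\mathsf J_t|^3\lesssim t^{3/2-\nu}$. By \eqref{phi2} and \eqref{second},
\[
|\bar\phi-\phi|\lesssim\omega d,\qquad|\partial_X^j\bar\phi|\lesssim((d+t^{-\nu})/t)^{j/2}\ \ (j=1,2,3),\qquad|\partial_t\bar\phi|\lesssim\min(d/t,N^{8/5}).
\]
In $\sN\bar\phi$, the jumps used by $\mathsf J$ cancel exactly. The quadratic terms have a nonpositive sum, by Jensen's inequality. The jumps $k\le k_0$ are handled as before, and the remaining ones by \eqref{second}. So
\[
\sN\bar\phi\le C(\omega+t^\nu d)/t .
\]

\emph{Step 3: induction over dyadic times.} On $[\tau,2\tau]$, use
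\[
\psi^+=\phi+a+b(\phi-\Psi),\qquad\psi^-=\bar\phi-a-b(\bar\phi-\Psi),\qquad\dot b=C\tau^{\nu-1},\quad\dot a=C(\omega+b)/\tau .
\]
The map $\sN$ is convex, because $\alpha'>0$. So Step 2 gives $\pm\sN\psi^\pm\ge0$ as long as $b\le1$. If also $a\le1$ and $b,\tau$ are small, Proposition \ref{prop:comp} applies with reference $0$ and
\[
\delta=1,\qquad g=d_\tau+M\tau^{-\nu},\qquad\e=C(\omega+b_\tau+\tau^\nu).
\]
Its error is $O(\e+\tau^\nu d)$. So we can restart at time $2\tau$ with
\[
b_{2\tau}=b_\tau+C\tau^\nu,\qquad a_{2\tau}=a_\tau+C(\omega+b_\tau+\tau^\nu).
\]
By \eqref{poisson}, we can start at $\tau=N^{-8/5}$ with $a=0$ and $b=\tau^\nu$. Summing over the scales up to a small constant $\tau_*$, we find that with probability at least $1-C/M-o(1)$,
\begin{equation}\label{final}
|\h_t-\phi_t|\le C\omega\log N+\mathsf b_t\,d,\qquad\mathsf b_t=C(\omega+t^\nu)\le\tfrac12,\qquad N^{-8/5}\le t\le\tau_* .
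\end{equation}

\emph{Step 4: conclusion.} By \eqref{final}, $\h\ge(1-\mathsf b_t)\phi+\mathsf b_t\Psi-o(1)\ge\Psi-o(1)$. If $\bZ_0\ne0$, then also $\phi\le C_\sigma(1+X^2)$ for $t\ge\sigma$. So at time $\tau_*/2$ we have $-M'-6qX^2\le\h\le M'(1+X^2)$ for some $M'$. We can apply \eqref{final} again from that time, with $7q$ in place of $q$. Finitely many restarts reach time $T$. Since $q$ is arbitrarily small, the tightness hypothesis and (i) of Proposition \ref{prop:id} follow. If $\bZ_0=0$, then $\phi\to+\infty$ locally uniformly at each stage, and $\bZ^N\to0$ as required.

Now let $N\to\infty$ and then restrict to times $t\le\sigma\to0$. Then $\mathsf b_t\log(1/t)\to0$, uniformly in $t\geq N^{-8/5}$. On compact sets, \eqref{final} gives $\bZ^N_t=(1+o(1))u_t$ where $u_t\ge t$, and $\bZ^N_t\lesssim t^{1/3}$ elsewhere. In the limit it also gives $\bZ_t\le C_M(1+\mathsf H_t*\bZ_0)e^{CqX^2}$. This proves (ii) of Proposition \ref{prop:id}.

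Finally, suppose $\bZ_0^N\to\bZ_0$ locally uniformly. The same comparison with $u_t$, and \eqref{poisson} for $t\le N^{-8/5}$, show that $\sup_{t\le\sigma}|\bZ^N_t-\bZ_0|\to0$ locally uniformly in probability. This gives convergence up to time $0$. \qed

\subsection{Proof of Proposition \ref{prop:id}}
Fix $\sigma>0$. For large $A$, the event $\cE=\{|\h|\le A(1+X^2)\text{ on }[\sigma/2,T]\times\R\}$ has probability close to $1$. Apply Sections \ref{sec:ent} and \ref{sec:reg} from time $\sigma/2$, with $\phi=0$. Proposition \ref{prop:reg} gives tightness and continuity of limit points. Condition on any subset of $\cE$ whose probability is bounded below. By Proposition \ref{prop:ent}, $\sup_{t\geq\sigma}\fH_r$ and $\int_\sigma^T\fI_r\,dt$ are then bounded in $N$, for each fixed $r$.

Let $0\le\varphi\in C_c^\infty(\R)$ be nonzero. Define $\mu=N^{1/2}\theta$ by $N^{1/2}\tanh\theta=-\lambda$, so that $\mu=-\lambda+O(1/N)$. Let $G=\log\av{\varphi e^{\mu\h}}$. Its gradient $W$ is a field. On $\cE$, both $W$ and its modulus are bounded, and $|\nabla_1W|\lesssim N^{-1/2}$.

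Let $\sG^{1}=\alpha\sS_1+\alpha'\sA_1-\mathfrak v_N\partial$. For $k\le N$ use \eqref{pb} with $k'=1$. For $k>N$, \eqref{pointwise} gives $|\sS_kG|\lesssim k^2$ on $\cE$, and \eqref{pa} bounds $\E\sS_1G$. Together with \eqref{pc},
\[
|\E_\Q(\sG-\sG^1)G|\lesssim(1+\fI_r^{1/2})\sum_kk^2\alpha_k\min(1,kN^{-1/2})
\]
for a fixed large $r$. The sum tends to $0$. Conditioning on $\cE\cap\{\pm\int_\sigma^t(\sG-\sG^1)G>\epsilon\}$ shows that these events have vanishing probability. So $\int_\sigma^t(\sG-\sG^1)G\to0$ in probability for each $t$.

By \eqref{gartner} and the choices of $\theta$ and $\mathfrak v_N$, on $\cE$ we have
\[
\sG^1G=\frac\alpha2\frac{\av{\varphi''e^{\mu\h}}}{\av{\varphi e^{\mu\h}}}-\frac\alpha2\Gamma_1(G)+o(1).
\]
For fixed $k$, $\Gamma_k(G)=k^2N^{-1}\sum_xW_x^2(1-\eta_x\eta_{x+k})+o(1)$. Under the uniform law, $W$ is tight as a continuous function, so $N^{-1}\sum_xW_x^2\eta_x\eta_{x+k}\to0$ in probability by the law of large numbers. Bounded entropy transfers this to $\PP(\cdot|\cE)$ at each time $t\ge\sigma$. The bound $\Gamma_k(G)\lesssim k^2$ lets us sum over $k$.

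The martingale $G_t-G_\sigma-\int_\sigma^t\sG G$ has jumps of size $O(N^{-1/2})$, and its bracket has bounded derivative on $\cE$. Such martingales are tight, and their joint limits are continuous local martingales whose brackets are the limits of the brackets \cite[VI.4.13, IX.1.17]{JS}. Here the limiting bracket has derivative $\alpha\lambda^2\int\bZ^2\varphi^2/(\int\bZ\varphi)^2$. By It\^o's formula,
\[
\int\bZ_t\varphi-\int\bZ_\sigma\varphi-\frac\alpha2\int_\sigma^t\!\!\int\bZ_s\varphi''
\]
is a continuous local martingale with bracket $\alpha\lambda^2\int_\sigma^t\!\int\bZ_s^2\varphi^2$. Linearity and polarization extend this to all $\varphi$. Since $\bZ>0$, dividing this martingale measure by $-\lambda\alpha^{1/2}\bZ$ gives a white noise. Thus $\bZ$ is a weak solution of \eqref{SHE} on $[\sigma,T]$.

By (i) we may test against the heat kernel, so $\bZ$ is also a mild solution. Let $\bZ^*$ be the standard mild solution started from $\bZ_\sigma$ with the same noise. Take $q$ small depending on $T$, and let $\mathfrak t$ be the first time after $\sigma$ at which $\sup_Xe^{-qX^2}\bZ$ exceeds a level $M$. The function $D_t=\E[(\bZ_t-\bZ^*_t)^2\mathbf 1_{t<\mathfrak t}]$ is at most $C_Me^{CqX^2}$, and it satisfies $D_t\le\alpha\lambda^2\int_\sigma^t\mathsf H_{t-s}^2*D_s\,ds$. Iterating gives $D=0$. Letting $M\to\infty$ gives $\bZ=\bZ^*$.

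So $\bZ_{\sigma+\cdot}$ has the law of $\int\mathcal Z_t(X,Y)\bZ_\sigma(Y)\,dY$, where $\mathcal Z$ is an independent fundamental solution of \eqref{SHE}. By its Wiener chaos expansion, $\mathcal Z_t(X,Y)$ is $L^2$-continuous in $Y$, with norm $O(\mathsf H_t(X-Y))$. Hence (ii) lets us send $\sigma\to0$ in the finite-dimensional distributions. \qed

\end{document}
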